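\documentclass[a4paper,11pt,oneside,reqno]{amsart}
\usepackage{amssymb,amsfonts,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\MM}{\mathcal{M}_1^+}
\newcommand{\e}{\mathrm{e}}
\newcommand{\df}{\overset{\mathrm{def}}{=}}
\DeclareMathOperator{\Cost}{Cost}
\DeclareMathOperator{\Gibbs}{Gibbs}
\DeclareMathOperator{\Parisi}{Parisi}
\DeclareMathOperator{\law}{law}

\begin{document}
\title[Quenched LDP for the Ising perceptron]{A quenched large deviation principle and a Gibbs variational formula for the Ising perceptron}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Bolthausen and Kistler that the empirical distribution of the fields in the Ising perceptron obeys a quenched large deviation principle, and we identify the rate function. The starting point is the recent Parisi formula for the free energy, which we show to be convex in a suitable variable and to have a unique minimizer. We also find exactly where the quenched and annealed rates agree, and the storage capacity for an arbitrary Borel constraint.
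\end{abstract}

\maketitle

\section{Introduction}

The Hamiltonian of a perceptron is a linear functional of an empirical measure. This led Bolthausen and Kistler \cite{BK} to conjecture that the Ising perceptron satisfies a quenched version of Sanov's theorem. They did not propose a rate function. Their main theorem, offered as evidence, is such a principle for a hierarchical model built on the GREM. There the rate function is a relative entropy restricted by finitely many constraints, and it is dual to a Parisi formula with a unique minimizer. Kistler and Sebastiani \cite{KS} extended the analysis to nonhierarchical GREMs.

For the perceptron itself, the free energy with a general activation was long known only at small density or high temperature \cite{Ta,BNSX}. A Parisi formula for all densities and all bounded activations has now been obtained by OpenAI \cite{OA}; see Chen and Mourrat \cite{CM} for another approach and for an account of related work by Fu and Sohn. This formula concerns linear functionals, and it is an infimum of an expression with no apparent convexity. It does not cover hard constraints. For those, the capacity is known for symmetric intervals \cite{APZ,PX,ALS} and, with a computer-assisted step, for the half-line $[0,\infty)$ \cite{DS,Hu,Sh}. For broad classes of constraints there is a sharp threshold sequence \cite{Xu,NS}, which could a priori oscillate with the size of the system.

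In this paper we prove the conjecture at every density and give the rate function as a variational problem over martingales. The formula of \cite{OA} is used as an input and is not reproved. Given that formula, the existence of a rate function follows from a short differentiability argument. Its identification rests on a new fact: both terms of the Parisi functional are convex in the reciprocal of the integrated order parameter. This allows a minimax exchange, and it leads to the uniqueness of the Parisi measure. The entropy constraints of the GREM reappear, now indexed by a continuous parameter, and they describe precisely the set on which the quenched rate is the annealed one. Finally we pass to hard constraints, and obtain the limiting capacity and entropy for every Borel set.

\section{The Ising perceptron}

Fix $\alpha>0$, and put $n=\lfloor\alpha N\rfloor$ and $\Sigma_N=\{-1,1\}^N$. With independent standard Gaussians $g_{ij}$, let
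\[
X_{\sigma,i}\df\frac1{\sqrt N}\sum_{j=1}^Ng_{ij}\sigma_j,\qquad
L_{N,\sigma}\df\frac1n\sum_{i=1}^n\delta_{X_{\sigma,i}},\qquad\sigma\in\Sigma_N.
\]
Nothing is assumed about the joint law of the disorder for different $N$. We write $\mu$ for the standard Gaussian law and $H(\cdot\mid\cdot)$ for the relative entropy. The space $\MM(\R)$ of probability measures carries the weak topology and the Prohorov metric. The following notion is from \cite{BK}.

\begin{definition}
The family $\{L_{N,\sigma}\}$ satisfies a \textbf{quenched large deviation principle} (QLDP) with rate function $J$ if $J$ has compact level sets and, for every bounded continuous $\Phi:\MM(\R)\to\R$,
\[
\lim_{N\to\infty}\frac1N\log\sum_{\sigma}\exp[N\Phi(L_{N,\sigma})]=\log2+\sup_\nu\,[\Phi(\nu)-J(\nu)]\quad\text{a.s.}
\]
\end{definition}

Conjecture 2.2 of \cite{BK} asserts a QLDP for $\alpha=1$. We now describe the rate function. Let $\Delta$ be the set of probability measures $\zeta\ne\delta_1$ on $[0,1]$. For $\zeta\in\Delta$ put
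\[
m(t)\df\zeta([0,t]),\qquad D(t)\df\int_t^1m(s)\,ds,\qquad\gamma(t)\df\frac1{D(t)},
\]
with $\gamma(1)=\infty$. We add a subscript $\zeta$ when necessary.

A \emph{Brownian space} is a filtered probability space, satisfying the usual conditions, with a standard Brownian motion $(W_t)_{0\le t\le1}$ relative to its filtration. The space may vary in all suprema and infima below. A \emph{spin martingale} is a process $M_t=\int_0^t\theta_s\,dW_s$ with $|M_t|\le1$ and $\E M_t^2=t$ for all $t$. We set
\begin{equation}\label{defS}
w_M(t)\df(\E\theta_t)^2,\qquad S(\zeta)\df\sup_M\frac12\int_0^1\gamma(t)w_M(t)\,dt.
\end{equation}
A \emph{field martingale} is any right-continuous square integrable martingale $(Y_t)_{0\le t\le1}$ on a Brownian space. Its initial value may be random. It defines a finite measure $\rho_Y$ on $[0,1]$ and a cost:
\[
\rho_Y([0,t])\df\E(Y_t-W_t)^2,\qquad\Cost(\zeta,Y)\df\frac12\int_{[0,1]}\gamma\,d\rho_Y.
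\]
Let
\begin{equation}\label{defJ}
J(\nu)\df\log2+\inf_{Y:\ \law(Y_1)=\nu}\ \sup_{\zeta\in\Delta}\,[\alpha\Cost(\zeta,Y)-S(\zeta)].
\end{equation}

\begin{theorem}\label{ThLDP}
For every $\alpha>0$, the family $\{L_{N,\sigma}\}$ satisfies a QLDP with the rate function \eqref{defJ}. This function is convex, and the infimum in \eqref{defJ} is attained whenever it is finite.
\end{theorem}

The formula contains a family of constraints. Call $Y$ \emph{admissible} if
\[
\alpha\Cost(\zeta,Y)\le S(\zeta)\quad\text{for all }\zeta\in\Delta.
\]
Replacing $\zeta$ by $c\zeta+(1-c)\delta_1$, $0<c\le1$, divides both sides by $c$. So the supremum in \eqref{defJ} is infinite unless $Y$ is admissible, and $J\le\log2$ wherever $J$ is finite.

\begin{corollary}\label{CorSet}
Almost surely, the set $\{L_{N,\sigma}:\sigma\in\Sigma_N\}$ converges in the Hausdorff metric to $\{J<\infty\}=\{\law(Y_1):Y\text{ admissible}\}$.
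\end{corollary}

The measures which can be reached by Lipschitz algorithms have been described, also through a control problem, by Huang, Sellke and Sun \cite{HSS}. The corollary describes all the measures that occur.

We next compare $J$ with the annealed rate $\alpha H(\cdot\mid\mu)$. Let $\nu^{(t)}$ be the law of $\sqrt t\,x+\sqrt{1-t}\,z$ under $\nu(dx)\mu(dz)$, and put
\begin{gather*}
\Gamma(t)\df\sup_{h\ge0}\Big[\frac{(1+t)h}2-\int\log\cosh(h+\sqrt h\,z)\,\mu(dz)\Big],\\
\mathcal R_t\df\big\{\nu:\alpha H(\nu^{(t)}\mid\mu)\le\Gamma(t)\big\},\qquad0\le t\le1.
\end{gather*}
The function $\Gamma$ increases from $0$ to $\log2$, and $\Gamma(t)\sim t^2/4$ as $t\to0$.

\begin{theorem}\label{ThAnn}
One has $J\ge\alpha H(\cdot\mid\mu)$. Moreover, $J(\nu)=\alpha H(\nu\mid\mu)<\infty$ if and only if $\nu\in\bigcap_{0\le t\le1}\mathcal R_t$. For every $\alpha$ there are measures with $\alpha H(\nu\mid\mu)<J(\nu)<\infty$.
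\end{theorem}

The sets $\mathcal R_t$ are the counterparts of the sets $\mathcal R_j$ of \cite{BK}. In the GREM the rate is infinite outside their intersection, and the last assertion shows that this fails here. The same one-parameter comparison occurs in the replica symmetric formula for planted models \cite{BKMMZ}, which we do not use.

We turn to linear functionals, and first state the result of \cite{OA}. For $s\ge0$ and $0<d\le1$ let
\[
\mathcal T_{s,d}f(x)\df\frac1d\log\int\e^{df(x+\sqrt s\,z)}\mu(dz),\qquad\mathcal T_{s,0}f(x)\df\int f(x+\sqrt s\,z)\,\mu(dz).
\]
Take a partition $0=m_0<\dots<m_k=1$ and nondecreasing step functions $q,h$ on $(0,1)$, with values $q_j\in[0,1]$ and $h_j\ge0$ on $(m_j,m_{j+1})$. For bounded measurable $\phi:\R\to\R$, set
\begin{align*}
V_\phi(q)&\df\mathcal T_{q_0,m_0}\mathcal T_{q_1-q_0,m_1}\cdots\mathcal T_{1-q_{k-1},m_k}\phi\,(0),\\
\ell(h)&\df\mathcal T_{h_0,m_0}\mathcal T_{h_1-h_0,m_1}\cdots\mathcal T_{h_{k-1}-h_{k-2},m_{k-1}}\log\cosh\,(0)-h_{k-1}/2.
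\end{align*}
The functional $V_\phi$ extends $L^1$-continuously to all nondecreasing $q:(0,1)\to[0,1]$. For such $q$ let
\[
S_{\mathrm I}(q)\df\sup_h\Big[\ell(h)+\frac12\int_0^1hq\Big],
\]
where $h$ runs over the step functions above, on all partitions. Finally put $Z_N(\phi)=\sum_\sigma\exp\sum_{i\le n}\phi(X_{\sigma,i})$.

\begin{theorem}[{\cite[Theorem 2.3]{OA}}]\label{ThOA}
For every $\alpha>0$ and every bounded measurable $\phi$,
\[
\Lambda(\phi)\df\lim_{N\to\infty}\frac1N\E\log Z_N(\phi)-\log2=\inf_q\,[\alpha V_\phi(q)+S_{\mathrm I}(q)].
\]
\end{theorem}

We identify $q$ with its law $\zeta$ under Lebesgue measure. Then $V_\phi(\zeta)=\phi_0(0)$, where $\phi_t(x)$ solves the Parisi equation
\begin{equation}\label{PDE}
\partial_t\phi_t+\tfrac12\big(\phi_t''+m(t)(\phi_t')^2\big)=0,\qquad\phi_1=\phi.
\end{equation}
The associated diffusion is
\begin{equation}\label{SDE}
d\xi_t=m(t)\phi_t'(\xi_t)\,dt+dW_t,\qquad\xi_0=0.
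\end{equation}
Lemma \ref{LemPDE} gives these a meaning when $\phi$ is only measurable. Put
\[
\Parisi(\zeta,\phi)\df\alpha V_\phi(\zeta)+S(\zeta)-\log2,\qquad
\Gibbs(\phi,\nu)\df\alpha\int\phi\,d\nu-J(\nu).
\]
We will see that $S_{\mathrm I}(q)=S(\zeta)-\log2$, so that the first of these is the functional of Theorem \ref{ThOA}.

\begin{theorem}\label{ThDual}
Let $\phi$ be bounded and measurable. The set $\{\gamma_\zeta:\zeta\in\Delta\}$ is convex, and $\Parisi(\zeta,\phi)$ is a convex function of $\gamma_\zeta$. It has a unique minimizer $\zeta_\phi\in\Delta$. If $\nu_\phi$ is the law of $\xi_1$ for $\zeta=\zeta_\phi$, then
\[
\Gibbs(\phi,\nu_\phi)=\Parisi(\zeta_\phi,\phi)=\Lambda(\phi),
\]
and for all $\nu$
\begin{equation}\label{stab}
\Gibbs(\phi,\nu)\le\Lambda(\phi)-\alpha H(\nu\mid\nu_\phi).
\end{equation}
In particular $\nu_\phi$ is the only maximizer of $\Gibbs(\phi,\cdot)$.
\end{theorem}

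For the SK-model, uniqueness is due to Auffinger and Chen \cite{AC}. They prove convexity in $\zeta$ itself, using a convex terminal condition, which is not available here.

Our last result concerns hard constraints. For a Borel set $A\subset\R$ let
\begin{gather*}
Z_N(A)\df\#\{\sigma:X_{\sigma,i}\in A\text{ for all }i\le n\},\\
\Cost(\zeta,A)\df\inf\{\Cost(\zeta,Y):Y_1\in A\text{ a.s.}\},\qquad
\alpha_c(A)\df\inf_{\zeta\in\Delta}\frac{S(\zeta)}{\Cost(\zeta,A)}.
\end{gather*}

\begin{theorem}\label{ThCap}
Let $0<\mu(A)<1$. Then $0<\alpha_c(A)<\infty$. If $\alpha>\alpha_c(A)$, then almost surely $Z_N(A)=0$ for all large $N$. If $\alpha<\alpha_c(A)$, then almost surely
\[
\lim_{N\to\infty}\frac1N\log Z_N(A)=\inf_{\zeta\in\Delta}[S(\zeta)-\alpha\Cost(\zeta,A)]=\log2-\min_{\nu(A)=1}J(\nu)>0.
\]
\end{theorem}

This includes $A=[\kappa,\infty)$ for every margin $\kappa\in\R$. No claim is made at $\alpha=\alpha_c(A)$.

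In the proofs, $c$ and $C$ are positive constants which may change from line to line and never depend on $N$. The supremum norm is $\|\cdot\|$, and $\bar\gamma(t)=1/(1-t)$ is the function $\gamma$ of $\zeta=\delta_0$.

\section{Proofs}

\subsection{The entropy term}

\begin{lemma}\label{LemCone}
The set $\{\gamma_\zeta:\zeta\in\Delta\}$ is convex, and its elements satisfy
\begin{equation}\label{gammabd}
\max(\gamma(0),\bar\gamma(t))\le\gamma(t)\le\gamma(0)\bar\gamma(t).
\end{equation}
\end{lemma}

\begin{proof}
The functions $D_\zeta$ are exactly the concave nonincreasing functions on $[0,1)$ with $0<D(t)\le1-t$. A weighted harmonic mean is concave and increasing in its two arguments, so it preserves this class. The bounds say that $D(0)(1-t)\le D(t)\le\min(D(0),1-t)$.
\end{proof}

The next lemma writes the entropy term as a supremum of linear functions of $\gamma$. Martingales with $\E M_t^2=t$ occur in the algorithmic work \cite{EMS}, and martingale forms of Parisi formulas for Gaussian Hamiltonians are given in \cite{Mo,BM}.

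\begin{lemma}\label{LemS}
If $q$ has law $\zeta\in\Delta$, then $S_{\mathrm I}(q)+\log2=S(\zeta)$.
\end{lemma}

\begin{proof}
Write $F(h)=\ell(h)+\frac12\int hq$. Given a step function $h$, let $\hat m(s)$ be the Lebesgue measure of $\{h\le s\}$. Let $\psi_s(x)$, $s\ge0$, solve
\[
\partial_s\psi_s+\tfrac12\big(\psi_s''+\hat m(s)(\psi_s')^2\big)=0,\qquad\psi_s(x)=\log\cosh x-s/2\ \text{ for }s\ge\max h.
\]
The solution is given by the operators $\mathcal T$, and $\psi_0(0)=\ell(h)$. It is even in $x$, its $x$-derivatives are bounded, $|\psi_s'|\le1$ and $\psi_s''>0$. With a Brownian motion $B$, let
\[
d\chi_s=\hat m(s)\psi_s'(\chi_s)\,ds+dB_s,\quad\chi_0=0,\qquad p(s)\df\E\psi_s'(\chi_s)^2.
\]
It\^o's formula gives
\begin{equation}\label{itopsi}
d\psi_s'(\chi_s)=\psi_s''(\chi_s)\,dB_s,\quad p'(s)=\E\psi_s''(\chi_s)^2,\quad\frac d{ds}\E\psi_s''(\chi_s)=-\hat m(s)p'(s).
\end{equation}
After time $\max h$, the process $\chi$ is a mixture of Brownian motions with drifts $\pm1$, so $|\chi_s|\to\infty$. Hence $p$ is a $C^1$ diffeomorphism of $[0,\infty)$ onto $[0,1)$. We will use the standard first variation formula
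\begin{equation}\label{firstvar}
\partial\ell/\partial h_j=-\tfrac12(m_{j+1}-m_j)\,p(h_j),
\end{equation}
which holds along all segments in the closed cone $0\le h_0\le\dots\le h_{k-1}$, see \cite[Lemma 3.1]{OA}.

\textit{Step 1.} We prove that $S_{\mathrm I}(q)+\log2\ge S(\zeta)$. Assume first that $q$ is a step function and $\max q<r<1$. Let $M$ be a spin martingale, and let $\tau$ be a deterministic function on $[0,r]$ with $|\tau|$ bounded and bounded away from $0$. Put
\[
T(t)=\int_0^t\tau^2ds,\qquad h=T\circ q,\qquad\eta_t=\int_0^t\tau\,dW+\int_0^t\tau^2mM\,ds.
\]
Then $\hat m\circ T=m$, and the drift of $\psi_{T(t)}(\eta_t)$ is
\[
\tau^2m\big(M\psi'-\tfrac12(\psi')^2\big)\le\tfrac12\tau^2mM^2.
\]
Therefore
\[
\ell(h)\ge\E\log\cosh\eta_r-\frac12\int_0^r\tau^2(1+tm)\,dt.
\]
Since $\E M_t^2=t$ and $\int_{(t,1]}s\,\zeta(ds)=1-tm(t)-D(t)$, we also have
\[
\E M_r\eta_r=\int_0^r(\tau\,\E\theta_t+\tau^2tm)\,dt,\qquad\int_0^1hq=\int_0^r\tau^2(1-tm-D)\,dt.
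\]
Together these give
\begin{equation}\label{keyS}
F(h)+\log2\ge\int_0^r\big(\tau\,\E\theta_t-\tfrac12\tau^2D\big)\,dt+\E[\log(2\cosh\eta_r)-M_r\eta_r],
\end{equation}
with equality if $M_t=\psi'_{T(t)}(\eta_t)$ for $t\le r$. The last term is nonnegative. Let $\tau$ tend to $\gamma(t)\E\theta_t$, which is bounded on $[0,r]$, and then let $r\to1$. We get $S_{\mathrm I}(q)+\log2\ge\frac12\int\gamma w_M$.

A general $q$ is a limit from below of step functions with maximum less than $1$. As $S_{\mathrm I}$ is monotone, the inequality extends by Fatou's lemma.

\textit{Step 2.} Let $q$ be a step function with $\max q<1$. We maximize $F$ over the $h$ on a fixed partition on whose intervals $q$ is constant.

The function $f_d(x)=d^{-1}\log(2\cosh dx)$ decreases in $d$, and $\mathcal T_{s,d}f_d=f_d+sd/2$. Using this successively for $d=m_{k-1},\dots,m_1$ gives
\[
\ell(h)\le\frac{\log2}{m_1}+\sqrt{h_0}-\frac12\int_0^1h.
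\]
So $F$ tends to $-\infty$ at infinity, and it has a maximizer $h$.

Consider a maximal block $h_i=\dots=h_{i'}=s$. We may raise $h_{i'}$ alone, so \eqref{firstvar} gives $q_{i'}\le p(s)$. If $s>0$ we may lower $h_i$ alone, which gives $q_i\ge p(s)$. This also holds for $s=0$, as $p(0)=0$. Because $q$ is nondecreasing, we conclude that
\begin{equation}\label{phq}
p\circ h=q.
\end{equation}

Now let
\[
T=p^{-1},\quad\tau=\sqrt{T'},\quad W_t=\int_0^{T(t)}\sqrt{p'}\,dB,\quad M_t=\psi'_{T(t)}(\chi_{T(t)}).
\]
Then $M$ is a spin martingale with $\theta_t=\tau(t)\psi''_{T(t)}(\chi_{T(t)})$. By \eqref{phq} we have $h=T\circ q$ and $\eta_t=\chi_{T(t)}$. By \eqref{itopsi}, the function $\E\psi''_{T(t)}(\chi_{T(t)})$ has derivative $-m(t)$. It equals $1-t$ for $t\ge\max q$, so it is $D(t)$. Thus $\E\theta_t=\tau(t)D(t)$.

With these choices \eqref{keyS} is an equality. Its last term tends to $0$ as $r\to1$, because $\log(2\cosh x)-x\tanh x$ is bounded and vanishes at infinity. Hence
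\begin{equation}\label{attain}
F(h)+\log2=\frac12\int_0^1\gamma w_M\,dt\le S(\zeta),\qquad w_M=D^2T'.
\end{equation}

\textit{Step 3.} Let $q$ be general and let $h$ be any step function as above. Average $q$ over the intervals of the partition of $h$ and multiply by $1-\varepsilon$. Call the result $q^\varepsilon$, with law $\zeta^\varepsilon$. Since $D_\zeta(t)=\int_0^1(1-t\vee q(u))\,du$, Jensen's inequality gives $D_{\zeta^\varepsilon}\ge D_\zeta$. By Step 2,
\[
\ell(h)+\frac{1-\varepsilon}2\int_0^1hq+\log2\le S(\zeta^\varepsilon)\le S(\zeta).
\]
Let $\varepsilon\to0$ and take the supremum over $h$.
\end{proof}

We record what the proof gives for $q=0$. By \eqref{phq} the maximizer is $h=0$, so $S(\delta_0)=\log2$. The function $p$ becomes
\[
\bar p(s)=\int\tanh^2(s+\sqrt s\,z)\,\mu(dz)=\int\tanh(s+\sqrt s\,z)\,\mu(dz).
\]
Let $\bar T=\bar p^{-1}$. The bracket defining $\Gamma(t)$ has derivative $(t-\bar p(h))/2$ in $h$. With \eqref{attain}, we obtain a spin martingale $\bar M$ such that
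\begin{equation}\label{barM}
w_{\bar M}(t)=(1-t)^2\bar T'(t)>0,\qquad\Gamma(t)=\frac12\int_0^t\bar T\,ds,\qquad\Gamma(1)=\log2.
\end{equation}
From \eqref{gammabd} it follows that
\begin{equation}\label{Sbd}
\max(\log2,\,c\gamma(0))\le S(\zeta)\le\gamma(0)\log2.
\end{equation}
In particular $S(\zeta)\to\infty$ as $\zeta\to\delta_1$, and $S_{\mathrm I}(q)=\infty$ for $q\equiv1$ by monotonicity. By \eqref{defS}, $S$ is convex in $\gamma$, and by Fatou's lemma it is lower semicontinuous in $\zeta$. As $V_\phi$ is bounded and continuous, Theorem \ref{ThOA} becomes
\begin{equation}\label{minP}
\Lambda(\phi)=\min_{\zeta\in\Delta}\Parisi(\zeta,\phi).
\end{equation}

\subsection{The pattern term}

We use two facts going back to F\"ollmer, see \cite{Fo,Le}.
\begin{itemize}
\item[(F1)] If $v$ is progressively measurable, the law of $(W_t+\int_0^tv)_{t\le s}$ has entropy at most $\frac12\E\int_0^sv^2$ relative to Wiener measure.
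\item[(F2)] If $H(\nu\mid\mu)<\infty$, the mixture of Brownian bridges from $0$ with endpoint law $\nu$ can be written as $W_t+\int_0^ta$. Here $(a_t)_{t<1}$ is a martingale, and $\frac12\E\int_0^ta^2=H(\nu^{(t)}\mid\mu)$ for $0\le t\le1$.
\end{itemize}

Fix $\zeta\in\Delta$. A \emph{control} is a progressively measurable process $u$ on a Brownian space with $\E\int_0^1mu^2<\infty$. We put $\xi^u_t=W_t+\int_0^tmu\,ds$. For regular terminal conditions the following representation is well known \cite{AC,JT}.

\begin{lemma}\label{LemPDE}
Let $\phi$ be bounded and measurable. There is a solution $(\phi_t)_{t<1}$ of the equation in \eqref{PDE}, integrated in time, with the following properties. It is bounded by $\|\phi\|$. Its $x$-derivatives of all orders are bounded and continuous on $[0,s]\times\R$ for $s<1$. Also $\phi_0(0)=V_\phi(\zeta)$, and $\phi_t(W_t)\to\phi(W_1)$ a.s. as $t\to1$. For every control,
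\begin{equation}\label{verif}
\E\phi(\xi_1^u)-\frac12\E\int_0^1mu^2\,dt=V_\phi(\zeta)-\frac12\E\int_0^1m\big(u_t-\phi_t'(\xi_t^u)\big)^2dt.
\end{equation}
If $\xi$ solves \eqref{SDE}, then $a_t=\phi_t'(\xi_t)$ is a martingale on $[0,1)$ and a control. Finally, for bounded measurable $f$,
\begin{equation}\label{smooth}
V_{\phi+f}(\zeta)\le V_\phi(\zeta)+\log\E\,\e^{f(\xi_1)}.
\end{equation}
\end{lemma}

\begin{proof}
If $\zeta$ has finite support in $[0,1)$, the operators $\mathcal T$ give a solution, and
\begin{equation}\label{sandwich}
\mathcal T_{1-t,0}\phi\le\phi_t\le\mathcal T_{1-t,1}\phi.
\end{equation}
We bound its derivatives uniformly in $\zeta$. Start the diffusion \eqref{SDE} from $x$ at time $t$. Then $\phi'_r(\xi_r)$ is a martingale, and $(\phi_r(\xi_r)+\|\phi\|)^2$ has drift at least $\phi_r'(\xi_r)^2$. Hence $(1-t)\phi_t'(x)^2\le4\|\phi\|^2$. For $j\ge2$ and $t<s<1$, differentiate Duhamel's formula
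\[
\phi_t=\mathcal T_{s-t,0}\phi_s+\frac12\int_t^sm(r)\,\mathcal T_{r-t,0}\big[(\phi_r')^2\big]\,dr
\]
$j$ times, placing one derivative on the heat kernel. Given bounds on the lower derivatives on $[0,s]$, this yields
\[
\|\partial_x^j\phi_t\|\le C(s-t)^{-1/2}+C\int_t^s(r-t)^{-1/2}\|\partial_x^j\phi_r\|\,dr.
\]
The singular Gronwall inequality gives $\|\partial_x^j\phi_t\|\le C(s-t)^{-1/2}$, and we can proceed by induction. By the equation, all $x$-derivatives are then Lipschitz in $t$ away from $t=1$, uniformly in $\zeta$.

For general $\zeta$, approximate by finitely supported measures and apply the Arzel\`a--Ascoli theorem. The limit is a solution with the same bounds, with $\phi_0(0)=V_\phi(\zeta)$, and with \eqref{sandwich}. Evaluated at $W_t$, both bounds in \eqref{sandwich} tend to $\phi(W_1)$ by martingale convergence.

It\^o's formula gives \eqref{verif} with $s<1$ in place of $1$ and $\phi_s$ in place of $\phi$. By (F1) the law of $\xi^u$ is absolutely continuous with respect to Wiener measure. So $\phi_s(\xi^u_s)\to\phi(\xi_1^u)$ a.s., and \eqref{verif} follows. Equation \eqref{SDE} has a unique solution on $[0,1)$. By It\^o's formula $a$ is a martingale, and $\frac12\E\int_0^sma^2=\E\phi_s(\xi_s)-\phi_0(0)\le2\|\phi\|$. Thus $a$ is a control, and $\xi=\xi^a$ extends to $t=1$.

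For any control $u$, the process $\xi^u$ solves \eqref{SDE} with $W$ replaced by $W+\int m(u_t-\phi_t'(\xi^u_t))\,dt$. On $[0,s]$ the solution is a fixed continuous function of the driving path. Apply (F1), use $m^2\le m$, and let $s\to1$ using the lower semicontinuity of the entropy. We get
\[
H(\law(\xi_1^u)\mid\law(\xi_1))\le\frac12\E\int_0^1m\big(u_t-\phi_t'(\xi_t^u)\big)^2dt.
\]
Taking for $u$ the optimal control for $\phi+f$, we obtain from \eqref{verif}
\[
V_{\phi+f}(\zeta)\le V_\phi(\zeta)+\E f(\xi_1^u)-H(\law(\xi_1^u)\mid\law(\xi_1)),
\]
which implies \eqref{smooth}.
\end{proof}

The next lemma is a version of a duality between the Parisi equation and the control of martingales due to Montanari and Zhou \cite{MZ,MZ2}. In their work the same function $\gamma$ appears as a Lagrange multiplier.

\begin{lemma}\label{LemV}
\textup{(a)} If $\Cost(\zeta,Y)<\infty$, there is a control $u$ on the same space with
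\[
\xi_1^u=Y_1,\qquad\E u_t^2=\int_{[0,t]}\gamma^2d\rho_Y,\qquad\frac12\E\int_0^1mu^2\,dt=\Cost(\zeta,Y).
\]
\textup{(b)} If a control $u$ is a martingale on $[0,1)$, then $Y_t=\E[\xi_1^u\mid\mathcal F_t]$ equals $\xi_t^u+D(t)u_t$ for $t<1$, and the relations in \textup{(a)} hold.

\noindent\textup{(c)} For bounded measurable $\phi$,
\begin{equation}\label{Vmart}
V_\phi(\zeta)=\max_Y\,[\E\phi(Y_1)-\Cost(\zeta,Y)].
\end{equation}
On any Brownian space, the only maximizer is given by $Y_t=\xi_t+D(t)\phi_t'(\xi_t)$ for $t<1$ and $Y_1=\xi_1$. Its cost is at most $2\|\phi\|$.
\end{lemma}

\begin{proof}
(a) Let $K=Y-W$ and $u_t=\gamma(0)K_0+\int_0^t\gamma\,dK$ for $t<1$. The second relation is the It\^o isometry, and the third follows by Fubini's theorem. Integration by parts gives
\begin{equation}\label{ibp}
K_t=\int_0^tmu\,ds+D(t)u_t.
\end{equation}
As $t\to1$, we have $\E(D(t)u_t)^2=\int_{[0,t]}(D(t)/D(s))^2\rho_Y(ds)\to0$ by dominated convergence. Finite cost forces $\rho_Y(\{1\})=0$, so $K_t\to K_1$ in $L^2$. Hence $Y_1=\xi_1^u$.

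(b) The martingale property of $u$ gives \eqref{ibp} for $K=Y-W$. So $K_0=D(0)u_0$ and $dK=D\,du$, which gives the second relation. There is no atom of $\rho_Y$ at $1$, because $K_1$ is $\mathcal F_{1-}$-measurable. The third relation follows as before.

(c) Combine (a) and (b) with \eqref{verif}. The last term of \eqref{verif} vanishes only if $\xi^u$ solves \eqref{SDE}, that is, if $\xi^u=\xi$.
\end{proof}

From (a) and (F1) we get
\begin{equation}\label{costH}
H(\law(Y_1)\mid\mu)\le\Cost(\zeta,Y).
\end{equation}

\begin{lemma}\label{LemStrict}
$V_\phi(\zeta)$ is a convex function of $\gamma_\zeta$. It is strictly convex unless $\phi$ is constant almost everywhere.
\end{lemma}

\begin{proof}
Convexity is clear from \eqref{Vmart}. Let $\phi$ not be a.e. constant, and suppose that the value of $V_\phi$ at $(\gamma+\tilde\gamma)/2$ is the mean of its values at $\gamma$ and $\tilde\gamma$. We mark the objects belonging to $\tilde\gamma$ with a tilde. The maximizer in \eqref{Vmart} for the midpoint is then a maximizer for both $\gamma$ and $\tilde\gamma$. So for $0<t<1$, almost surely,
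\[
\xi_t+D(t)\phi_t'(\xi_t)=\tilde\xi_t+\tilde D(t)\tilde\phi_t'(\tilde\xi_t).
\]
Both sides depend continuously on the driving path, and so the identity holds for every continuous path started at $0$. Add to such a path a function which vanishes on $[0,t-\varepsilon]$ and then moves linearly to $x$ at time $t$. The drifts are bounded on $[0,t]$, so $\xi_t$ and $\tilde\xi_t$ both change by $x+O(\varepsilon)$. Letting $\varepsilon\to0$,
\[
\xi_t-\tilde\xi_t=\tilde D(t)\tilde\phi_t'(\tilde\xi_t+x)-D(t)\phi_t'(\xi_t+x)\qquad\text{for all }x\in\R.
\]
The right side has a bounded primitive in $x$. Therefore $\xi_t=\tilde\xi_t$, and $\tilde\phi_t'=r(t)\phi_t'$ with $r=D/\tilde D$. Both $\phi_t'(\xi_t)$ and $r(t)\phi_t'(\xi_t)$ are thus martingales, so that
\begin{equation}\label{ratio}
(r(t)-r(s))\,\phi_s'(\xi_s)=0\quad\text{a.s.},\qquad0<s<t<1.
\end{equation}

We claim that $\phi_s$ is not constant. This is backward uniqueness, and we recall the classical argument \cite{BT}. Suppose $\phi_s\equiv b$, and put $v_t=(\phi_t-b)/\cosh$. As $\phi_t(W_t)\to\phi(W_1)$, there is $t_1\in(s,1)$ with $v_{t_1}\ne0$. On $[s,t_1]$ we have $\partial_tv+\frac12v''=f$ with $|f|\le C(|v|+|v'|)$. As long as $v_t\neq0$, the quotient $Q=\|v'\|_{L^2}^2/(2\|v\|_{L^2}^2)$ satisfies
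\[
-\frac{dQ}{dt}\le\frac{\|f\|_{L^2}^2}{2\|v\|_{L^2}^2}\le C(1+Q),\qquad\frac d{dt}\log\|v\|_{L^2}\le C(1+Q).
\]
As $t$ decreases from $t_1$ to $s$, the quotient therefore stays bounded, and $\|v_t\|_{L^2}$ stays away from $0$. This contradicts $v_s=0$.

The law of $\xi_s$ has full support, so \eqref{ratio} shows that $r$ is constant. Then $\tilde\phi_t(W_t)-r\phi_t(W_t)$ is deterministic, and so is its limit $(1-r)\phi(W_1)$. Hence $r=1$ and $\gamma=\tilde\gamma$.
\end{proof}

\subsection{The Gibbs variational principle: Proof of Theorems \ref{ThLDP} and \ref{ThDual}}

Let $\mathcal K$ be the set of pairs $(\nu,\rho)$, with $\rho$ a finite measure on $[0,1]$, such that $\law(Y_1)=\nu$ and $\rho_Y\le\rho$ for some field martingale $Y$.

\begin{lemma}\label{LemK}
$\mathcal K$ is convex, and $\{(\nu,\rho)\in\mathcal K:\rho([0,1])\le R\}$ is weakly compact for every $R$.
\end{lemma}

\begin{proof}
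For convexity, choose between two pairs $(W,Y)$ by an independent coin toss at time $0$. On the set in question $\int x^2d\nu\le2+2R$, so it suffices to prove that it is closed.

Let $(\nu_k,\rho_k)\to(\nu,\rho)$, with corresponding pairs $(W^k,Y^k)$. Let $I$ be a countable dense subset of $[0,1]$, consisting of $1$ and of points which are not atoms of $\rho$. Along a subsequence, $(W^k,(Y^k_t)_{t\in I})$ converges in law to some $(W,(Y_t)_{t\in I})$. In the filtration generated by the limit, $W$ is a Brownian motion, and $(Y_t)_{t\in I}$ is a martingale by the $L^2$ bound. With $K=Y-W$, Fatou's lemma gives
\[
\E K_t^2\le\rho([0,t]),\qquad\E(K_t-K_s)^2\le\rho((s,t]),\qquad s<t\text{ in }I.
\]
Pass to right limits along $I$ and to the usual augmentation of the filtration. This gives a field martingale with terminal law $\nu$, for which these inequalities hold at all times. Thus $\rho_Y\le\rho$.
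\end{proof}

The first step of the next proof follows a known route. Differentiability of a free energy which is both convex and an infimum is used in \cite{Pa}. Chen and Issa \cite{CI} derive quenched large deviations for spin observables from differentiability and the G\"artner--Ellis theorem.

\begin{proof}[Proof of Theorem \ref{ThLDP}]
\textit{Step 1.} We prove a QLDP with the rate function
\begin{equation}\label{Legendre}
J_0(\nu)\df\sup_{\phi\in C_b(\R)}\Big[\alpha\int\phi\,d\nu-\Lambda(\phi)\Big].
\end{equation}
For bounded measurable $\phi$, take a minimizer in \eqref{minP}, and let $\nu_\phi$ be the corresponding law of $\xi_1$. By \eqref{smooth},
\begin{equation}\label{upper}
\Lambda(\phi+f)\le\Lambda(\phi)+\alpha\log\int\e^fd\nu_\phi.
\end{equation}
So the right derivative of $s\mapsto\Lambda(\phi+sf)$ at $0$ is at most $\alpha\int f\,d\nu_\phi$, and the left derivative is at least this number. But $\Lambda$ is convex, being a limit of convex functions. It is therefore G\^ateaux differentiable, with derivative $\alpha\nu_\phi$.

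Changing one pattern $(g_{ij})_{j\le N}$ changes $\log Z_N(\phi)$ by at most $2\|\phi\|$. By the bounded differences inequality and the Borel--Cantelli lemma,
\begin{equation}\label{as}
N^{-1}\log Z_N(\phi)\to\log2+\Lambda(\phi)\quad\text{a.s.}
\end{equation}
Moreover, by Chebyshev's inequality and a union bound,
\[
\PP[\exists\sigma:L_{N,\sigma}(|x|>R)\ge\varepsilon]\le2^{N+n}R^{-2\varepsilon n},
\]
which is summable for large $R$. So almost surely the collection of all the $L_{N,\sigma}$ is tight. Choose a countable subset of $C_c^\infty(\R)$ of which every $\phi\in C_b(\R)$ is a bounded, locally uniform limit. Tightness extends \eqref{as} from this subset to all of $C_b(\R)$, outside a single null set.

We now use \cite[Corollary 4.6.14]{DZ}: an exponentially tight sequence of laws on a locally convex Hausdorff space satisfies a large deviation principle if its limiting logarithmic moment generating function is finite and G\^ateaux differentiable. The rate function is the Legendre transform, and it has compact level sets. We apply this, for fixed disorder, to $2^{-N}\sum_\sigma\delta_{L_{N,\sigma}}$ on the space of finite signed measures in duality with $C_b(\R)$. Since $n/N\to\alpha$, we get a large deviation principle with speed $N$ and rate $J_0$ on the closed subset $\MM(\R)$. Varadhan's lemma gives the QLDP.

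\textit{Step 2.} We show that $J_0=J$. Put
\[
I(\rho)\df\log2+\sup_{\zeta\in\Delta}\Big[\frac\alpha2\int\gamma\,d\rho-S(\zeta)\Big].
\]
This function is convex, increasing and lower semicontinuous. Taking $\zeta=\delta_0$ shows that $I(\rho)\ge\frac\alpha2\rho([0,1])$. We have $J(\nu)=\inf\{I(\rho):(\nu,\rho)\in\mathcal K\}$. By Lemma \ref{LemK}, this infimum is attained when finite, and $J$ is convex with compact level sets.

Fix $\phi\in C_b(\R)$, and consider
\[
\mathcal L(\nu,\rho;\gamma_\zeta)\df\alpha\int\phi\,d\nu-\frac\alpha2\int\gamma_\zeta\,d\rho+S(\zeta)-\log2.
\]
The set $\mathcal K'=\{(\nu,\rho)\in\mathcal K:\int\bar\gamma\,d\rho\le4\|\phi\|\}$ is compact and convex. On it, $\mathcal L$ is finite by \eqref{gammabd} and \eqref{Sbd}, and it is affine and upper semicontinuous in $(\nu,\rho)$. It is convex in $\gamma_\zeta$, which ranges over a convex set. These are the hypotheses of Fan's minimax theorem \cite{Fan}. For every $\zeta$, the maximizer in Lemma \ref{LemV}(c) gives a point of $\mathcal K'$. So \eqref{minP} yields
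\[
\Lambda(\phi)=\inf_\zeta\max_{\mathcal K'}\mathcal L=\max_{\mathcal K'}\inf_\zeta\mathcal L\le\sup_{\mathcal K}\inf_\zeta\mathcal L\le\inf_\zeta\sup_{\mathcal K}\mathcal L=\Lambda(\phi).
\]
Hence $\Lambda(\phi)=\sup_\nu[\alpha\int\phi\,d\nu-J(\nu)]$, and the Fenchel--Moreau theorem gives $J=J_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorSet}]
The set $\{J<\infty\}=\{J\le\log2\}$ is compact. By the large deviation upper bound, the proportion of $\sigma$ for which $L_{N,\sigma}$ has distance at least $\varepsilon$ from it is eventually less than $2^{-N}$, and so it is zero. Cover the set by finitely many open $\varepsilon$-balls centered in it. By the lower bound, each of them eventually contains some $L_{N,\sigma}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThDual}]
Convexity follows from \eqref{defS} and Lemmas \ref{LemCone} and \ref{LemStrict}. A minimizer exists by \eqref{minP}. It is unique by Lemma \ref{LemStrict}, unless $\phi$ is a.e. constant. In that case $V_\phi$ is constant, and $\delta_0$ is the only minimizer of $S$ because $w_{\bar M}>0$.

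By \eqref{defJ} and \eqref{Vmart}, we have $\Gibbs(\phi+f,\nu)\le\Lambda(\phi+f)$ for all bounded measurable $f$. With \eqref{upper} this becomes
\[
\Gibbs(\phi,\nu)\le\Lambda(\phi)-\alpha\Big[\int f\,d\nu-\log\int\e^fd\nu_\phi\Big],
\]
and optimizing over $f$ gives \eqref{stab}. Finally, $\alpha\nu_\phi$ is the derivative of the convex function $\Lambda$ at $\phi$. So \eqref{Legendre} gives $J(\nu_\phi)\le\alpha\int\phi\,d\nu_\phi-\Lambda(\phi)$, which is the remaining inequality.
\end{proof}

\subsection{The annealed region: Proof of Theorem \ref{ThAnn}}

Taking $\zeta=\delta_0$ in \eqref{defJ} and using \eqref{costH}, we get $J\ge\alpha H(\cdot\mid\mu)$.

\textit{Step 1.} Let $\nu\in\bigcap_t\mathcal R_t$. Take $a$ from (F2), and let $Y$ be the martingale of Lemma \ref{LemV}(b) for $\zeta=\delta_0$. On $[0,1)$ put $d\kappa=w_{\bar M}\,dt-\alpha\,d\rho_Y$. Then $\int\bar\gamma\,d|\kappa|<\infty$, and
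\[
\int_{[0,t]}\bar\gamma^2d\kappa=\bar T(t)-\alpha\E a_t^2.
\]
By Fubini's theorem, \eqref{barM} and (F2), for $0\le s\le1$,
\[
\frac12\int(1-t\vee s)\,\bar\gamma(t)^2\kappa(dt)=\log2-\alpha H(\nu\mid\mu)-\big[\Gamma(s)-\alpha H(\nu^{(s)}\mid\mu)\big].
\]
The bracket is nonnegative and vanishes at $s=0$. Integrating in $s$ against any $\zeta\in\Delta$, we obtain
\[
\int(1/\bar\gamma-D_\zeta)\,\bar\gamma^2d\kappa\ge0.
\]
By Lemma \ref{LemCone}, we may replace $D_\zeta$ here by $1/((1-\varepsilon)\bar\gamma+\varepsilon\gamma_\zeta)$. After division by $\varepsilon$, the integrand lies between $0$ and $\gamma_\zeta-\bar\gamma$, and it tends to the latter as $\varepsilon\to0$. By \eqref{gammabd} and dominated convergence, $\int(\gamma_\zeta-\bar\gamma)\,d\kappa\ge0$. Thus for all $\zeta$
\[
S(\zeta)-\alpha\Cost(\zeta,Y)\ge\frac12\int\gamma_\zeta\,d\kappa\ge\frac12\int\bar\gamma\,d\kappa=\log2-\alpha H(\nu\mid\mu),
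\]
which gives $J(\nu)\le\alpha H(\nu\mid\mu)$.

\textit{Step 2.} Assume $J(\nu)=\alpha H(\nu\mid\mu)<\infty$. Then $\nu\in\mathcal R_1$, since $J(\nu)\le\log2$. Let $Y$ attain the infimum in \eqref{defJ}, and let $u$ be the control of Lemma \ref{LemV}(a) for $\zeta=\delta_0$. Then
\[
\frac12\E\int_0^1u^2dt=\Cost(\delta_0,Y)=H(\nu\mid\mu).
\]
By (F1) and the chain rule for the entropy, $\xi^u$ is a Brownian bridge given its endpoint. So for $0<s<1$, the variable $\xi^u_s/\sqrt s$ has law $\nu^{(s)}$, and (F1) gives $\frac12\E\int_0^su^2\ge H(\nu^{(s)}\mid\mu)$.

Let $\zeta_\varepsilon=(1-\varepsilon)\delta_0+\varepsilon\delta_s$. Its function $\gamma$ is at least $\bar\gamma(t)+\varepsilon(s-t)_+\bar\gamma(t)^2$, and so
\begin{equation}\label{costeps}
\Cost(\zeta_\varepsilon,Y)\ge H(\nu\mid\mu)+\varepsilon H(\nu^{(s)}\mid\mu).
\end{equation}
To compute $S(\zeta_\varepsilon)$, it suffices by \eqref{phq} to consider step functions equal to $0$ on $(0,1-\varepsilon)$ and to a number $h$ on $(1-\varepsilon,1)$, where
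\[
s=\frac{\int\tanh^2(\sqrt h\,z)\cosh^{1-\varepsilon}(\sqrt h\,z)\,\mu(dz)}{\int\cosh^{1-\varepsilon}(\sqrt h\,z)\,\mu(dz)}\ge\int\tanh^2(\sqrt h\,z)\,\mu(dz).
\]
The inequality holds because both factors increase with $|z|$. It bounds $h$ uniformly in $\varepsilon$. The corresponding value of $F$ is
\begin{multline*}
\frac1{1-\varepsilon}\log\int\cosh^{1-\varepsilon}(\sqrt h\,z)\,\mu(dz)-\frac h2+\frac{\varepsilon hs}2\\
=\varepsilon\Big[\frac{(1+s)h}2-\int\log\cosh(h+\sqrt h\,z)\,\mu(dz)\Big]+O(\varepsilon^2).
\end{multline*}
Hence $S(\zeta_\varepsilon)\le\log2+\varepsilon\Gamma(s)+O(\varepsilon^2)$. Insert this and \eqref{costeps} in
\[
\log2+\alpha\Cost(\zeta_\varepsilon,Y)-S(\zeta_\varepsilon)\le J(\nu)=\alpha H(\nu\mid\mu).
\]
Letting $\varepsilon\to0$ gives $\nu\in\mathcal R_s$. The case $s=0$ is trivial.

\textit{Step 3.} Since $H(\nu^{(t)}\mid\mu)\ge\frac t2(\int x\,d\nu)^2$ and $\Gamma(t)=o(t)$, all measures in $\bigcap_t\mathcal R_t$ are centered. On the other hand, take $\sigma_j=\operatorname{sign}\sum_ig_{ij}$. The mean of $L_{N,\sigma}$ tends a.s. to $\sqrt{2/(\pi\alpha)}$. Its second moment stays bounded, because the matrix $(g_{ij})$ has operator norm $O(\sqrt N)$. By Corollary \ref{CorSet}, any limit point is a noncentered measure with finite $J$. \qed

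\subsection{Hard constraints: Proof of Theorem \ref{ThCap}}

We replace soft constraints by hard ones, one pattern at a time. This scheme goes back to Talagrand \cite{Ta}, and estimates like the next one, for half-lines and intervals, are proved in \cite{Ta,Xu,NS}. To treat arbitrary Borel sets we first tilt the measure so that its overlaps concentrate, in the spirit of \cite{El}.

\begin{lemma}\label{LemOne}
Let $\mu(A)>0$, $\delta>0$ and $k\in\mathbb N$. There is a constant $C$ such that for every $N$ and every probability measure $G$ on $\Sigma_N$ with $\max_\sigma G(\sigma)\le\e^{-\delta N}$,
\[
\PP\big[G\{\sigma:X_{\sigma,1}\in A\}\le\e^{-v}\big]\le Cv^{-k},\qquad1\le v\le N.
\]
\end{lemma}

\begin{proof}
We may assume that $A$ is bounded. As the probability decreases in $v$, we may also assume that $v$ is large and $v\le\delta N$. We regard $G$ as a measure on the unit vectors $x=\sigma/\sqrt N$, and write $X_{\sigma,1}=\langle g,x\rangle$.

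\textit{Step 1.} Let $b(Q)$ be the barycenter of a probability measure $Q$, and let $\lambda=v/8$. Let $G'$ maximize $\lambda|b(Q)|^2-H(Q\mid G)$, and put $b=b(G')$. We have
\[
|b(Q)|^2=2\langle b,b(Q)\rangle-|b|^2+|b(Q)-b|^2.
\]
So $G'$ also maximizes $2\lambda\langle b,b(Q)\rangle-H(Q\mid G)$. It is therefore proportional to $\e^{2\lambda\langle b,x\rangle}G$, and $G'\le\e^{v/2}G$. The maximality of $G'$ now reads $\lambda|b(Q)-b|^2\le H(Q\mid G')$ for all $Q$. Taking for $Q$ the measure $G'$ conditioned on a half-space, we get
\begin{equation}\label{subg}
G'\{x:\langle x-b,y\rangle\ge r\}\le\e^{-\lambda r^2},\qquad|y|=1,\ r>0.
\end{equation}

The Shannon entropy of $G'$ is at least $\delta N/2$, while that of a sign with mean $s$ is at most $\sqrt{1-s^2}$. Subadditivity and Jensen's inequality give $1-|b|^2\ge\delta^2/4$. Write $b=|b|e$ with $|e|=1$, and let $x^\perp=x-\langle x,e\rangle e$. By \eqref{subg} with $y=\pm e$, the set $\{|x^\perp|\ge\delta/4\}$ has $G'$-measure at least $1/2$ for large $v$. Let $G''$ be $G'$ conditioned on this set.

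The variables $\eta_x=\langle g,x^\perp\rangle/|x^\perp|$ are standard Gaussians, independent of $\langle g,e\rangle$. Denote their correlations by $R(x,y)$, and put $\varepsilon=v^{-1/3}$. As $\langle x^\perp,y^\perp\rangle=\langle x-b,y^\perp\rangle$, the bound \eqref{subg} gives
\begin{equation}\label{badpairs}
(G''\otimes G'')\{|R(x,y)|>\varepsilon\}\le4\exp(-cv^{1/3}).
\end{equation}

\textit{Step 2.} We condition on $\langle g,e\rangle$. Up to an event of probability $O(v^{-k})$, its modulus is at most $v^{1/12}$. The event $\{\langle g,x\rangle\in A\}$ is then of the form $\{\eta_x\in A_x\}$, with
\[
A_x\subset[-L,L],\qquad L=Cv^{1/12},\qquad\mu(A_x)\ge\exp(-Cv^{1/6}).
\]
Put
\[
U_x=\frac{1_{A_x}(\eta_x)}{\mu(A_x)}-1,\qquad U=\int U_x\,G''(dx).
\]
If $U>-1/2$, then $G\{\langle g,x\rangle\in A\}\ge\frac14\exp(-v/2-Cv^{1/6})>\e^{-v}$. It thus suffices to show that $\E U^{2j}\le Cv^{-k}$ for $j=6k$.

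This moment is the average of $\E\prod_{l=1}^{2j}U_{x_l}$ over independent samples $x_l$ from $G''$. By \eqref{badpairs}, the tuples with a correlation exceeding $\varepsilon$ in modulus contribute at most $C\exp(Cv^{1/6}-cv^{1/3})$. For any other tuple, let $R$ be the symmetric matrix of correlations with its diagonal set to zero. The expectation equals
\[
f(R)=\sum_{I\subset\{1,\dots,2j\}}(-1)^{|I|}\int\frac{\exp\big[\frac12\langle y,(1-(1+R_I)^{-1})y\rangle\big]}{\det(1+R_I)^{1/2}}\prod_{l\in I}\mu(dy_l\mid A_{x_l}),
\]
where $R_I$ is the principal submatrix.

Keep the sets $A_{x_l}$ fixed. Then $f$ is holomorphic in the entries of $R$, and bounded by $C$, on the polydisc of radius $c/L^2$. It vanishes whenever a row of $R$ vanishes, because for real $R$ the corresponding factor is then centered and independent of the others. So every monomial of its Taylor series involves all $2j$ indices, and has degree at least $j$. The Schwarz lemma, applied to $z\mapsto f(zR)$, gives $|f(R)|\le C(\varepsilon L^2)^j\le Cv^{-j/6}$.
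\end{proof}

\begin{proof}[Proof of Theorem \ref{ThCap}]
By \eqref{costH}, (F2) and Lemma \ref{LemV}(b), we have $\Cost(\delta_0,A)=|\log\mu(A)|$. So \eqref{gammabd} gives
\[
|\log\mu(A)|\le\Cost(\zeta,A)\le\gamma(0)|\log\mu(A)|,
\]
and \eqref{Sbd} shows that $0<\alpha_c(A)<\infty$.

\textit{Step 1.} Let $f_\beta=-\beta1_{A^c}$. We claim that $V_{f_\beta}(\zeta)$ decreases to $-\Cost(\zeta,A)$ as $\beta\to\infty$. The maximizers $Y^\beta$ in \eqref{Vmart} satisfy
\[
-V_{f_\beta}(\zeta)=\beta\,\PP[Y_1^\beta\notin A]+\Cost(\zeta,Y^\beta)\le\Cost(\zeta,A).
\]
By Lemma \ref{LemK}, the pairs $(\law(Y_1^\beta),\rho_{Y^\beta})$ have a limit point $(\nu,\rho)\in\mathcal K$. By \eqref{costH} the $\mu$-densities of these laws are uniformly integrable, so $\nu(A^c)=0$. Lower semicontinuity gives $\Cost(\zeta,A)\le\frac12\int\gamma\,d\rho\le-\lim_\beta V_{f_\beta}(\zeta)$, which proves the claim. Exchanging two infima,
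\[
s_A\df\log2+\lim_{\beta\to\infty}\Lambda(f_\beta)=\inf_{\zeta\in\Delta}[S(\zeta)-\alpha\Cost(\zeta,A)].
\]

If $\alpha>\alpha_c(A)$, then $s_A<0$. For a large $\beta$, \eqref{as} shows that eventually $Z_N(A)\le Z_N(f_\beta)<1$, so $Z_N(A)=0$.

From now on let $\alpha<\alpha_c(A)$. Then $s_A\ge(1-\alpha/\alpha_c(A))\log2>0$. By Theorem \ref{ThDual}, $-\Lambda(f_\beta)=\min_\nu[\alpha\beta\nu(A^c)+J(\nu)]$. As $J$ has compact level sets and $J\ge\alpha H(\cdot\mid\mu)$, the argument just given also shows that $s_A=\log2-\min_{\nu(A)=1}J(\nu)$.

\textit{Step 2.} Fix $0<\delta<s_A$, and write $\operatorname{Log}x=\log\max(x,\e^{\delta N})$. Let $Z^{(i)}$ be the partition function in which the first $i$ patterns carry the weight $1_A$ and the others the weight $\e^{f_\beta}$. Thus $Z^{(0)}=Z_N(f_\beta)$ and $Z^{(n)}=Z_N(A)$.

Remove pattern $i$ from $Z^{(i)}$. Call the resulting partition function $Z'$ and its Gibbs measure $G$. If $Z'<\e^{\delta N}$, then $\operatorname{Log}Z^{(i-1)}=\operatorname{Log}Z^{(i)}=\operatorname{Log}Z'$. Otherwise the atoms of $G$ are at most $\e^{-\delta N}$, since all weights are at most $1$. In that case put
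\[
\pi=G\{\sigma:X_{\sigma,i}\in A\},\qquad\Theta=\min(N,-\log\pi).
\]
Given the other patterns, Lemma \ref{LemOne} with $k=5$ yields $\E\Theta^4\le C$, uniformly in $\beta$. Furthermore
\[
0\le\operatorname{Log}Z^{(i-1)}-\operatorname{Log}Z^{(i)}\le\min\big(N,\log(1+\e^{-\beta}/\pi)\big).
\]
For $N\ge\beta$ the right side is at most $\e^{-\beta/2}+(1+\Theta)1_{\{\Theta\ge\beta/2\}}$, which has mean at most $C/\beta$. Summing over $i$,
\[
0\le\E\operatorname{Log}Z_N(f_\beta)-\E\operatorname{Log}Z_N(A)\le CN/\beta.
\]
By \eqref{as} and bounded convergence, $N^{-1}\E\operatorname{Log}Z_N(f_\beta)\to\log2+\Lambda(f_\beta)$, since this number exceeds $\delta$. Letting $\beta\to\infty$ gives $N^{-1}\E\operatorname{Log}Z_N(A)\to s_A$.

In the same way, removing one pattern from $Z_N(A)$ changes $\operatorname{Log}Z_N(A)$ by a variable with bounded fourth moment. Hence the martingale differences obtained by revealing the patterns one at a time are bounded in $L^4$. By Burkholder's inequality, the fourth central moment of $\operatorname{Log}Z_N(A)$ is at most $CN^2$. The Borel--Cantelli lemma gives $N^{-1}\operatorname{Log}Z_N(A)\to s_A$ a.s. Since $s_A>\delta$, the same holds for $N^{-1}\log Z_N(A)$.
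\end{proof}

\end{document}
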